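# Uniform structural stability of pipe Poiseuille flow without symmetry, for every flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang and Xie proved uniform structural stability of Poiseuille flow in an infinite circular pipe with Navier boundary conditions, for axisymmetric forces of size at most $\Phi^{1/40}$, where $\Phi$ is the flux. We remove the symmetry assumption. The three-dimensional steady linearization is invertible for every flux and every positive slip coefficient, and also for the no-slip condition. The nonlinear problem has a locally unique solution for arbitrary $L^2$ forces of size $\varepsilon(1+\Phi)^\gamma$, for any $\gamma<1/6$. For axisymmetric forces we obtain $\gamma=1$ and an $H^2$ estimate uniform in the flux and the slip coefficient.

## 1. Introduction

Let $\mathbb D$ be the unit disc and $\Omega=\mathbb D\times\mathbb R$. We study
$$u\cdot\nabla u-\Delta u+\nabla P=F,\qquad \operatorname{div}u=0,\qquad \int_{\mathbb D}u^z\,dx_\perp=\Phi\ge0,$$
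with the Navier condition
$$u^r=0,\qquad (2D(u)e_r+\alpha u)_{\rm tan}=0\quad\text{on }\partial\Omega. \tag{1.1}$$
Here $D(u)$ is the symmetric gradient, and $\alpha=\infty$ means $u=0$ on $\partial\Omega$. The Poiseuille flow is $Ue_z$, where
$$U=U_1+a(1-r^2),\qquad U_1=\frac{4\Phi}{\pi(4+\alpha)},\qquad a=\frac{2\alpha\Phi}{\pi(4+\alpha)}.$$
Thus $a\le\Phi$, and $U$ is comparable to $\Phi\big(1-r+(1+\alpha)^{-1}\big)$.

Write $u=Ue_z+v$ and $v=(v_\perp,w)$, where $w=v^z$. Put $\varphi=rv^r$ and
$$Lv=U\partial_zv-2a\varphi e_z-\Delta v.$$
The linear and nonlinear problems are
$$Lv+\nabla P=F, \tag{1.2}$$
$$Lv+v\cdot\nabla v+\nabla P=F. \tag{1.3}$$
We seek $v$ in the space $\mathcal H$ of divergence-free $H^2(\Omega)$ fields satisfying (1.1). Such fields have zero flux.

### Known results

For axisymmetric $F$, Wang and Xie [1] proved that the solution of (1.2) satisfies
$$\|v\|_{H^1}+(1+\Phi)^{-1/4}\|v\|_{H^2}+\Phi^{3/7}\|\partial_zw\|_{L^2}+\Phi^{4/5}\|v^r\|_{L^2}\le C\|F\|_{L^2}.$$
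They solved (1.3) when $\|F\|_{L^2}\le\varepsilon$, and when $\Phi$ is large and $\|F\|_{L^2}\le\Phi^{1/40}$. Their constants are uniform for $\alpha\ge\alpha_0>0$, and for $\alpha\ge0$ if there is no swirl. In a periodic pipe they obtained a uniform $H^{3/2}$ bound and the exponent $1/32$ [2]. The no-slip case is treated in [3, 4]. Recently Sha, Wang and Xie [5] proved that bounded, unforced, no-slip axisymmetric flows with $u^z\ge0$ are Poiseuille flows. All these results require axisymmetry.

Without symmetry, Li and Wu [6] prove uniqueness for $F=0$ when $\Phi\le2\pi\sqrt{40/7}$ or $\Phi\le c(1+\alpha)/\alpha$. Chen, Wei and Zhang [7] prove linear stability of the no-slip flow under general axially periodic perturbations at high Reynolds number. This does not cover the axial frequencies $|\xi|\sim1/\Phi$, which are always present in the infinite pipe. For the two-dimensional channel, invertibility at every flux was proved by Galdi, Gazzola, Korobkov, Ren and Sperone [8], with constants depending on the flow. I know of no corresponding result for the three-dimensional pipe.

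### New results

Fix $\alpha_0>0$.

**Theorem 1.** *Let $\Phi\ge0$ and $\alpha\in[\alpha_0,\infty]$. For every $F\in L^2(\Omega)$, problem (1.2) has a unique solution $v\in\mathcal H$, and*
$$\|v_\perp\|_{H^2}+(1+\Phi)^{-1}\|w\|_{H^2}\le C\|F\|_{L^2}. \tag{1.4}$$
*The power of $\Phi$ is optimal. If $F$ is axisymmetric, then so is $v$, and*
$$\|v\|_{H^2}+\Phi^{1/2}\|\partial_zv\|_{L^2}+\Phi^{5/6}\|v^r\|_{L^2}\le C\|F\|_{L^2}. \tag{1.5}$$
*The constant $C$ depends only on $\alpha_0$.*

**Theorem 2.** *Let $\Phi\ge0$ and $\alpha\in[\alpha_0,\infty]$.*

*(a) Let $0\le\gamma<1/6$. There are $\varepsilon,C>0$, depending only on $\alpha_0$ and $\gamma$, such that for every $F$ with*
$$\|F\|_{L^2}\le\varepsilon(1+\Phi)^\gamma,$$
*problem (1.3) has a solution $v\in\mathcal H$ satisfying (1.4). It is unique in a ball of $\mathcal H$ specified in §6. In particular, every solution $\tilde v\in\mathcal H$ with $\|\tilde v\cdot\nabla\tilde v\|_{L^2}\le\varepsilon(1+\Phi)^\gamma$ equals $v$.*

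*(b) In the class of axisymmetric forces and solutions, the same holds with $\gamma=1$, and $v$ satisfies (1.5).*

In the class of axisymmetric fields without swirl, unique solvability of (1.2), estimate (1.5) and Theorem 2(b) hold for all $\alpha\in[0,\infty]$ with absolute constants. We call this the *swirl-free setting* and treat it simultaneously.

Since $\|v\cdot\nabla v\|_{L^2}\le C\|v\|_{H^{5/4}}^2$, Poiseuille flow is the only unforced solution in $Ue_z+\mathcal H$ within $H^{5/4}$-distance $c(1+\Phi)^{\gamma/2}$. For large $\Phi$, the uniqueness class in (b) contains the one in [1]. We do not claim global uniqueness, or that the exponents in Theorem 2 are optimal.

### Method

The axisymmetric theory rests on the imaginary part of the energy identity, as in [1, 3]. For other modes this identity has no sign, because of the term $2a\varphi e_z$. We split each mode along a helical Killing field, which amounts to using the variables of Burridge and Drazin [9]. The main new step consists of Lemmas 6 and 7. There, Hardy inequalities with explicit constants control the coupling of the two parts at every Reynolds number.

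Throughout, $\lesssim$ hides constants independent of $\Phi$, $\alpha$ and the frequencies.

## 2. Fourier modes

Fix $n\in\mathbb Z$ and $\xi\ne0$. A *mode* is a scalar or vector field whose cylindrical components are functions of $r$ times $e^{i(n\theta+\xi z)}$. By conjugation and reflection, we may assume $n\ge0$ and $\xi>0$.

In §§2–4, norms and inner products are taken on $\mathbb D$ with measure $dx_\perp/2\pi$. Thus $\int g=\int_0^1g\,r\,dr$ for radial $g$. We write $\|\cdot\|$ for the $L^2$ norm and a prime for $d/dr$. The operator $\nabla$ includes $\partial_z=i\xi$. Set
$$R=a\xi,\quad m=(n^2+\xi^2)^{1/2},\quad \Lambda_0=(\Phi\xi)^{1/3}+(U_1\xi)^{1/2},\quad\Lambda=1+m+\Lambda_0.$$
Note that $R\le\Lambda_0^3$. Let $\mu=\min(1,\xi/n)$, with $\mu=1$ if $n=0$, and write $y_\mu=(y_\perp,\mu y^z)$.

A mode $y\in H^1$ is *admissible* if $\operatorname{div}y=0$ and $y^r(1)=0$. If $\alpha=\infty$, we also require $y(1)=0$ and omit all boundary terms containing $\alpha$. Define
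$$\mathfrak a(v,y)=2\int D(v):\overline{D(y)}+\alpha\,v(1)\cdot\overline{y(1)},\qquad \mathfrak a(y)=\mathfrak a(y,y).$$
For admissible $y$, integration by parts gives $\int\partial_iy_j\,\overline{\partial_jy_i}=-|y^\theta(1)|^2$. Hence
$$\mathfrak a(y)-\alpha|y(1)|^2=\|\nabla y\|^2-|y^\theta(1)|^2=\|\operatorname{curl}y\|^2-2|y^\theta(1)|^2. \tag{2.1}$$

The mode problem is to find an admissible $v$ with
$$\mathfrak a(v,y)+\langle i\xi Uv-2a\varphi e_z,y\rangle=\langle F,y\rangle\quad\text{for all admissible }y. \tag{2.2}$$
An $H^1$ weak solution of the Stokes system with $L^2$ force and homogeneous Navier or Dirichlet condition is locally $H^2$ up to a smooth boundary, with $H^1$ pressure [10, 11]. So solutions of (2.2) lie in $H^2$ and satisfy (1.1) and (1.2). We use this fact only qualitatively.

Sections 2–4 prove the following estimate.

**Proposition 3.** *Every solution of (2.2) satisfies $\Lambda^2\|v_\mu\|+\|v_\mu\|_{H^2}\lesssim\|F_\mu\|$.*

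We will use two elementary bounds. For $0<\delta\le1/2$ and any $H^1$ mode $y$,
$$\int_{r>1-\delta/\Lambda}|y|^2\lesssim\frac\delta\Lambda\|y\|\|y\|_{H^1},\qquad \xi U\gtrsim\frac{\delta\Lambda_0^3}{\Lambda}\quad\text{for }r\le1-\delta/\Lambda. \tag{2.3}$$
The first follows from $\sup_{[1/2,1]}|y|^2\lesssim\|y\|\|y\|_{H^1}$. The second follows from $U\gtrsim\Phi(1-r)+U_1$.

**Lemma 4.** *For admissible $y$,*
$$\|y\|_{H^1}^2+m^2\|y\|^2\lesssim\mathfrak a(y),\qquad \Lambda^2\|y\|^2\lesssim\mathfrak a(y)+\xi\int U|y|^2.$$

*Proof.* If $\alpha\ge\alpha_0$, then $|y(1)|^2\le\mathfrak a(y)/\alpha_0$. The first bound follows from (2.1), Poincaré's inequality and $n\|y\|\lesssim\|y\|_{H^1}$. In the swirl-free setting, (2.1) gives $\|\nabla y\|^2\le\mathfrak a(y)$. Poincaré's inequality then applies because $y_\perp(1)=0$ and $\int y^z=0$.

If $\Lambda_0\le\Lambda/2$, the second bound follows from the first. Otherwise (2.3) with $\delta=1/2$ gives
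$$\Lambda^2\|y\|^2\lesssim\xi\int U|y|^2+\Lambda\|y\|\|y\|_{H^1},$$
and we apply Young's inequality. ∎

**Lemma 5.** *Every solution of (2.2) satisfies*
$$\|v_\mu\|_{H^2}+\Lambda\|v_\mu\|_{H^1}\lesssim\|F_\mu\|+\Lambda^2\|v_\mu\|, \tag{2.4}$$
$$\|v\|_{H^2}+\Lambda^2\|v\|+\xi\|Uv\|\lesssim\|F\|+a\|\varphi\|. \tag{2.5}$$

*Proof.* Let $N$ be the right side of (2.4). The vorticity $\omega=\operatorname{curl}v$ satisfies
$$(i\xi U+\xi^2-\Delta_\perp)\omega=\operatorname{curl}F-i\xi\nabla U\times v+2a\nabla\varphi\times e_z.$$
The last two terms contribute $O(R|v_\perp|)$ to the axial component. Since $\varphi'=-i(nv^\theta+\xi rw)$, they contribute $O(R|w|+an|v_\perp|)$ to the horizontal components. Also $\mu an\le R\le\Lambda^3$. Therefore $\zeta=(\mu\omega_\perp,\omega^z)$ satisfies
$$|\langle(i\xi U+\xi^2-\Delta_\perp)\zeta,y\rangle|\lesssim N(\|\nabla_\perp y\|+\Lambda\|y\|),\qquad y\in H_0^1(\mathbb D).$$

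Let $\ell=r^\Lambda\zeta(1,\theta)$, $d=\Lambda^{1/2}|\zeta(1)|$ and $S=\|\nabla_\perp\zeta\|+\Lambda\|\zeta\|$. Since $\xi U\lesssim\Lambda^2+\Lambda^3(1-r)$, direct integration gives
$$\|\nabla_\perp\ell\|+\Lambda\|\ell\|+\Lambda^{-1}\|(\xi U+\xi^2)\ell\|\lesssim d.$$
Test with $y=\zeta-\ell$ and take real parts. This yields $\|\nabla_\perp\zeta\|^2\lesssim N(S+d)+Sd$. The trace inequality gives $d^2\lesssim\Lambda\|\zeta\|S$. By Young's inequality,
$$S\lesssim N+\Lambda\|\zeta\|\lesssim N+\Lambda\|v_\mu\|_{H^1}.$$

The div–curl estimate for planar fields tangent to $\partial\mathbb D$ gives
$$\|v_\perp\|_{H^2}\lesssim\|\omega^z\|_{H^1}+\xi\|w\|_{H^1}. \tag{2.6}$$
Moreover, $\nabla_\perp w-i\xi v_\perp$ is $\omega_\perp$ rotated through a right angle. Since $\xi\le\mu\Lambda$, we obtain $\|v_\mu\|_{H^2}\lesssim N+\Lambda\|v_\mu\|_{H^1}$. The inequality $\|y\|_{H^1}^2\lesssim\|y\|\|y\|_{H^2}$ now proves (2.4).

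For (2.5), regard $G=F+2a\varphi e_z$ as the force. Then $\mathfrak a(v)+i\xi\int U|v|^2=\langle G,v\rangle$, so Lemma 4 gives $\Lambda^2\|v\|\lesssim\|G\|$. The argument above, with $\mu$ replaced by $1$ and no $\varphi$ term, gives $\|v\|_{H^2}\lesssim\|G\|$.

Finally, $y=i\xi Uv+2a\varphi e_z$ is divergence-free and tangent to the wall, so it is orthogonal to $\nabla P$. Since $y+\nabla P=F+\Delta v+4a\varphi e_z$, the bound for $\xi\|Uv\|$ follows. ∎

By (2.4), Proposition 3 reduces to the bound $\Lambda^2\|v_\mu\|\lesssim\|F_\mu\|$.

## 3. Proof of Proposition 3 for $n=0$

Here $\varphi'=-i\xi rw$ and $\varphi(0)=\varphi(1)=0$. Hence $\langle\varphi,w\rangle$ is real, and $\|\varphi\|\le\|v^r\|\le\min(1,\xi)\|v\|$. Testing (2.2) with $v$ gives
$$\xi\int U|v|^2\le\|F\|\|v\|,\qquad \mathfrak a(v)\le\|F\|\|v\|+\frac{C\Lambda_0^3}{1+\xi}\|v\|^2. \tag{3.1}$$

Suppose $\Lambda_0\le c_0(1+\xi)$, with $c_0$ small. By Lemma 4 the last term can be absorbed, and $\Lambda^2\|v\|\lesssim\|F\|$.

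Otherwise $\Lambda\lesssim\Lambda_0$. Then (2.3), (3.1) and (2.4) give
$$\Lambda^2\|v\|^2\lesssim\delta^{-1}\|F\|\|v\|+\delta\|v\|\big(\|F\|+\Lambda^2\|v\|\big).$$
A small fixed $\delta$ finishes the proof. ∎

## 4. Proof of Proposition 3 for $n\ge1$

### 4.1 The helical splitting

Set
$$k=\frac\xi n,\quad \rho=\frac1{1+k^2r^2},\quad\kappa=(n^2+\xi^2r^2)^{1/2},\quad s_0=1-r^2,\quad s=s_0+\frac2\alpha.$$
Then $\xi U=Rs$, $\rho\kappa^2=n^2$, $r\rho'=-2\rho(1-\rho)$ and $k\le m$. For a scalar mode $g$, we have $|\nabla g|^2=|g'|^2+\kappa^2|g|^2/r^2$.

The field $h=e_z-kre_\theta$ satisfies $D(h)=0$ and $|h|^2=1/\rho$. The derivative $h\cdot\nabla$ annihilates scalar modes. Put $\psi=\varphi/n$ and $g=2ik\rho\,v\cdot h$. Incompressibility reads $v^\theta+krw=i\psi'$. Hence $v=p+q$, where
$$p=\frac{n\psi}re_r+i\rho\psi'(e_\theta+kre_z),\qquad q=\frac{g}{2ik}h.$$
Both parts are admissible and lie in $H^2$. They are pointwise orthogonal, and
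$$|p|^2=\rho|\nabla\psi|^2,\qquad |p^z|\le\mu|p|,\qquad |p|\lesssim|v_\mu|\lesssim|p|+\mu|q|. \tag{4.1}$$
We have $\psi(0)=\psi(1)=0$. Since $v$ is continuous and $n\ge1$, both $g$ and $v^r+iv^\theta$ vanish at $r=0$.

Define
$$E=\|p\|^2,\qquad A=\mathfrak a(p),\qquad T=4k^2\mathfrak a(q),\qquad c=\mathfrak a(q,p).$$
Let $\mathcal D\psi=(r\rho\psi')'/(r\rho)-\kappa^2\psi/r^2$. Direct computation gives
$$\operatorname{curl}p=i\rho(\mathcal D\psi)h,\qquad 2D(gh)=\nabla g\otimes h+h\otimes\nabla g,\qquad 2D(p)h=-2k\,e_z\times p.$$
For the last identity, use $p\cdot h=0$ and $h\cdot\nabla p=p\cdot\nabla h=-ke_z\times p$. Together with (2.1), these identities give
$$A=\int\rho|\mathcal D\psi|^2+(\alpha-2\rho(1))\rho(1)|\psi'(1)|^2, \tag{4.2}$$
$$T=\int\frac{|\nabla g|^2}\rho+\alpha\frac{|g(1)|^2}{\rho(1)},\qquad c=-\int\rho\,\nabla g\cdot\overline{\nabla\psi}. \tag{4.3}$$

Now test (2.2) with $p$ and with $4k^2q$. Using $(r^2\rho)'=2r\rho^2$, we obtain
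$$A+c-R\Gamma+iRQ=e_1:=\langle F,p\rangle, \tag{4.4}$$
$$T+4k^2\bar c+iRZ-4iR\int\psi\bar g=e_2:=4k^2\langle F,q\rangle, \tag{4.5}$$
where
$$Q=\int s|p|^2-2\int\rho^2|\psi|^2,\qquad \Gamma=2\operatorname{Im}\int r\rho\,\psi\bar\psi',\qquad Z=\int\frac{s|g|^2}\rho.$$

### 4.2 Inequalities with explicit constants

Put $\tau=\min(1/2,1/m)$.

**Lemma 6.** *There is a function $f$ with $|f|\le3|p|$, $E=\int|f|^2$ and $Q\ge\int s|f|^2$. Moreover:*

*(a) $AQ^2\ge E^3+E^2Q$ and $A\ge m^2E/6$.*

*(b) $\int\rho|\psi|^2/s_0\le\frac2{15}E$, $\ \int\rho|\psi|^2/s_0^2\le E$, and $|\Gamma|\le\tau E$.*

*(c) $|c|^2\le TE$ and $4k^2|c|^2\le\frac89TA$.*

The proof does not use the equation. In particular, (c) holds with $q$ replaced by any admissible $H^2$ mode parallel to $h$.

*Proof.* **Step 1: a factorization.** Let $H=\xi rI_n'(\xi r)/I_n(\xi r)$, where $I_n$ is the modified Bessel function and $I_n'$ its derivative. Then $H(0)=n$ and $rH'=\kappa^2-H^2$.

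Wherever $H>\kappa$, the difference $H-\kappa$ is decreasing. Hence $H\le\kappa$. Wherever $H=\kappa/2$, we have $r(H-\kappa/2)'\ge3\kappa^2/4-\kappa/2>0$. Hence $H\ge\kappa/2$. So $b=\kappa^2/H$ satisfies
$$\kappa\le b\le2\kappa,\qquad b(0)=n,\qquad r(\rho b)'=\rho(\kappa^2-b^2). \tag{4.6}$$
Write $\partial_bg=g'-bg/r$. By (4.6), any two scalar modes satisfy
$$\rho\,\nabla g_1\cdot\overline{\nabla g_2}=\rho\,\partial_bg_1\,\overline{\partial_bg_2}+r^{-1}(\rho b\,g_1\bar g_2)'. \tag{4.7}$$
Cauchy–Schwarz gives $|\partial_bg|^2\le(1+b^2/\kappa^2)|\nabla g|^2$.

Set $f=\sqrt\rho\,\partial_b\psi$. Then $|f|\le3|p|$, and $f(0)=-(v^r+iv^\theta)(0)=0$. By (4.7),
$$E=\int|f|^2,\qquad Q=\int s|f|^2+2\int\rho(b-\rho)|\psi|^2\ge\int s|f|^2.$$

**Step 2: the form $A$.** Let $\beta=b+\rho$. By (4.6), $\sqrt\rho\,\mathcal D\psi=f'+\beta f/r$. Expand the square in (4.2) and integrate by parts:
$$A=\int|f'|^2+\int\frac V{r^2}|f|^2+(\alpha+b(1)-\rho(1))|f(1)|^2, \tag{4.8}$$
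where
$$V=\beta^2-r\beta'=2b^2-\kappa^2+(4\rho-2)b+2\rho-\rho^2.$$
We claim that
$$V\ge\frac{\kappa^2}6,\qquad V\ge\frac92\rho(1-\rho)\Big(1+\frac{b^2}{\kappa^2}\Big). \tag{4.9}$$

Let $V_0$ be the last expression for $V$ with $b$ replaced by $\kappa$. Since $b\ge\kappa\ge1$,
$$V-V_0=(b-\kappa)(2b+2\kappa+4\rho-2)\ge b^2-\kappa^2.$$
Since $\rho\kappa^2\ge1$,
$$V_0-2\rho+\rho^2\ge\kappa^2-2\kappa+\frac4\kappa=\Big(\kappa-\frac32\Big)^2+\kappa+\frac4\kappa-\frac94\ge\frac74.$$
Thus $V\ge\max(7/4,\kappa^2-2\kappa)\ge\kappa^2/6$.

Next, $7\rho-8\rho^2\le49/32<7/4$, so $V_0\ge9\rho(1-\rho)$. Also
$$\tfrac92\rho(1-\rho)/\kappa^2\le\tfrac92\rho^2(1-\rho)\le1.$$
Combining these two bounds with $V\ge V_0+b^2-\kappa^2$ proves (4.9).

**Step 3: proof of (a).** Since $\kappa/r\ge m$, (4.8) and (4.9) give $A\ge m^2E/6$. Expand $0\le\int|f'+rf/s|^2$, and use $s(1)=2/\alpha$ and $r^2\ge1-s$:
$$\int|f'|^2+\frac\alpha2|f(1)|^2\ge\int\Big(\frac2s+\frac{r^2}{s^2}\Big)|f|^2\ge\int\Big(\frac1s+\frac1{s^2}\Big)|f|^2.$$
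If $\alpha=\infty$, there is no boundary term, because $f(1)=0$ and $f$ is Lipschitz near $1$. For $E>0$, Jensen's inequality with probability density $|f|^2/E$ gives $A\ge E^2/Q+E^3/Q^2$.

**Step 4: proof of (b).** Let $\Psi=\sqrt\rho\,\psi$, so that $f=\Psi'-(\beta-1)\Psi/r$. For $j=1,2$, integration by parts gives
$$0\le\int\Big|f+\frac{jr\Psi}{s_0}\Big|^2=E+(j^2-2j)\int\frac{r^2|\Psi|^2}{s_0^2}-2j\int\frac{\beta|\Psi|^2}{s_0}.$$
Here $\beta\ge\kappa+\kappa^{-2}\ge3\cdot2^{-2/3}>15/8$. The choice $j=2$ gives the first inequality in (b), and $j=1$ gives the second.

Since $\Gamma=2\operatorname{Im}\int r\Psi\bar f$ and $4r^2\le1/s_0$, we get $|\Gamma|\le(2/15)^{1/2}E\le E/2$. Also $|\Gamma|\le2\int\rho|\psi||\psi'|\le E/m$.

**Step 5: proof of (c).** By (4.3) and (4.7),
$$c=-\int\sqrt\rho\,(\partial_bg)\bar f,\qquad \int\rho|\partial_bg|^2\le\int\rho|\nabla g|^2\le T.$$
Hence $|c|^2\le TE$. Cauchy–Schwarz with a different weight gives
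$$|c|^2\le T\int\rho^2(1+b^2/\kappa^2)|f|^2.$$
Since $k^2\rho^2=\rho(1-\rho)/r^2$, (4.9) and (4.8) yield $4k^2|c|^2\le\frac89TA$. ∎

### 4.3 The key estimate

**Lemma 7.** *For each $K\ge1$ there is $C_K$ such that, whenever $R\le Km^3$,*
$$m^2E\le C_K\big(|e_1|+m^{-2}|e_2|\big).$$

*Proof.* We may normalize $E=1$. Suppose $|e_1|\le\eta m^2$ and $|e_2|\le\eta m^4$. We show that this is impossible for small $\eta=\eta(K)$. Constants in $O(\cdot)$ depend only on $K$.

Write $c=-c_1-ic_2$ with $c_1,c_2$ real. By (4.4),
$$A\le c_1+\tau R+\eta m^2,\qquad |c_2-RQ|\le\eta m^2. \tag{4.10}$$
Multiply (4.5) by $1-3i$ and take real parts. By Lemma 6(b),
$$4\sqrt{10}\,\Big|\int\psi\bar g\Big|\le4\sqrt{10}\,\Big(\frac{2Z}{15}\Big)^{1/2}\le3Z+\frac{16}9.$$
Therefore
$$T\le\tfrac{16}9R+4k^2(c_1-3c_2)+O(\eta m^4). \tag{4.11}$$
Since $|c|^2\le T$, it follows that $|c|=O(m^2)$.

We claim that
$$\max\big(c_1^2/9,\ c_2^2,\ 2c_1c_2\big)\le\tfrac{16}9R+O(\eta m^4). \tag{4.12}$$
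If $c_1\le3c_2$, this follows at once from $|c|^2\le T$ and (4.11).

Suppose instead that $c_1>3c_2$. By (4.10), $c_1$ and $c_2$ are both at least $-3\eta m^2$. By Lemma 6(c), $|c|^2=\vartheta T$ for some $\vartheta\in[0,1]$ with $4k^2\vartheta\le\frac89A$. We show that
$$4k^2\vartheta\le\tfrac89(c_1+3c_2)+O(\eta m^2). \tag{4.13}$$

- If $Q\ge\tau/3$, then (4.10) gives $A\le c_1+3c_2+4\eta m^2$, and (4.13) follows.
- If $Q<\tau/3$, use $k\le1/\tau$ and $AQ^2\ge1$. They give
$$4k^2\le4(Q/\tau)^2(c_1+\tau R+\eta m^2)\le\tfrac49(c_1+3c_2)+O(\eta m^2),$$
and (4.13) follows again.

Multiply (4.11) by $\vartheta$ and insert (4.13):
$$c_1^2+c_2^2\le\tfrac{16}9R+\tfrac89(c_1^2-9c_2^2)+O(\eta m^4).$$
Thus $c_1^2/9+9c_2^2\le\frac{16}9R+O(\eta m^4)$, which proves (4.12).

If $R\le\eta^{1/2}m^3$, then (4.10) and (4.12) give $A=O(\eta^{1/4}m^2)$. This contradicts $A\ge m^2/6$.

So $R>\eta^{1/2}m^3$. In (4.12) we may replace $c_2$ by $RQ$, at a cost of $O(\eta m^4)$. Dividing by $R$ and using $\tau=\min(1/2,1/m)$ gives
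$$\tau RQ^2\le\tfrac89+O(\eta^{1/2}),\qquad c_1Q^2\le\tfrac89Q+O(\eta^{1/2}mQ).$$
By (4.10) and Lemma 6(a),
$$AQ^2\le\tfrac89(1+Q)+O(\eta^{1/2})(1+m^2Q^2)\le\big(\tfrac89+O(\eta^{1/2})\big)AQ^2.$$
Since $AQ^2\ge1$, this is impossible for small $\eta$. ∎

### 4.4 Conclusion of the proof

We first bound $q$ in terms of $p$. Define
$$q_1=\frac{2a\varphi\rho h}{i\xi U+\Lambda^2}=\frac{\chi\rho\psi}{2ik}h,\qquad \chi=\frac{4iR}{iRs+\Lambda^2},\qquad q_2=q-q_1.$$
We have $|\chi|\le4\min(1/s,\Lambda)$, $|\chi'|\le|\chi|^2/2\le8\Lambda/s$ and $|\rho'|\le k\rho$. Since $q_1(1)=0$, (4.3) and Lemma 6(b) give
$$\Lambda\|q_1\|+\mathfrak a(q_1)^{1/2}\lesssim(\Lambda/k)\|p\|.$$

The component of $e_z$ along $h$ is $\rho h$. So testing (2.2) with $q_2$ gives
$$\mathfrak a(q_2)+i\xi\int U|q_2|^2=\langle F+\Lambda^2q_1,q_2\rangle-\mathfrak a(q_1,q_2)-\mathfrak a(p,q_2).$$
By Lemma 6(c), $|\mathfrak a(p,q_2)|\le2k\|p\|\,\mathfrak a(q_2)^{1/2}$. Apply Lemma 4 to $q_2$ and add the bound for $q_1$:
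$$\Lambda\|q\|+\mathfrak a(q)^{1/2}\lesssim\Lambda^{-1}\|F\|+(\Lambda/k+k)\|p\|. \tag{4.14}$$

Note that $k/\Lambda\le k/m\le\mu\le k$ and $\mu\|F\|\le\|F_\mu\|$. Hence (4.14), (4.1) and (2.4) imply
$$\mu\Lambda^2\|q\|+\Lambda^2\|v_\mu\|+\Lambda\|v_\mu\|_{H^1}\lesssim\|F_\mu\|+\Lambda^2\|p\|. \tag{4.15}$$
It remains to prove $\Lambda^2\|p\|\lesssim\|F_\mu\|$. By (4.1), $|e_1|\lesssim\|F_\mu\|\|p\|$. Let $K_0\ge1$ be a constant, chosen in Case 1.

**Case 1: $\Lambda_0\ge K_0m$.** Then $\Lambda\le3\Lambda_0$. By (4.4), Lemma 6(c) and (4.14),
$$RQ\le|c|+|e_1|\lesssim(\Lambda+k^2)E+\|F_\mu\|\|p\|.$$
Split $E=\int|f|^2$ at $r=1-\delta/\Lambda$. We have $\int\xi U|f|^2\le RQ$ and $|f|\lesssim|v_\mu|$. So (2.3) and (4.15) give
$$E\lesssim\frac{RQ}{\delta\Lambda^2}+\delta\big(E+\Lambda^{-4}\|F_\mu\|^2\big).$$
Since $(\Lambda+k^2)/\Lambda^2\le2/K_0$, it follows that
$$E\lesssim\Big(\delta+\frac1{\delta K_0}\Big)E+\frac{\|F_\mu\|\|p\|}{\delta\Lambda^2}+\frac{\|F_\mu\|^2}{\Lambda^4}.$$
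The implicit constant is independent of $\delta$ and $K_0$. Fix $\delta$ small and then $K_0$ large. The required bound follows.

**Case 2: $\Lambda_0<K_0m$.** Then $\Lambda\lesssim m$ and $R\le K_0^3m^3$. Also $m^{-2}|e_2|\le4\|F_\mu\|\,\mu\|q\|$. Lemma 7 and (4.15) give
$$\Lambda^2\|p\|^2\lesssim\|F_\mu\|\big(\|p\|+\Lambda^{-2}\|F_\mu\|\big).$$
This completes the proof of Proposition 3. ∎

## 5. Proof of Theorem 1

### Existence and estimates

The form $\mathfrak a$ is coercive by Lemma 4, and the other terms in (2.2) are compact. Proposition 3 and the Fredholm alternative show that (2.2) is uniquely solvable. The solution operator is continuous in $\xi\neq0$: if we use $\xi w$ as the unknown in place of $w$, the admissible space does not depend on $\xi$.

Let a hat denote the Fourier transform in $z$. From now on, $\|\cdot\|$ is the $L^2(\mathbb D)$ norm of functions with arbitrary angular dependence. Put
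$$\lambda(\xi)=1+|\xi|+(\Phi|\xi|)^{1/3},\qquad [y]=\lambda^2\|y\|+\|y\|_{H^2(\mathbb D)}.$$
Note that $\lambda\le\Lambda$. Summing the squares of the mode estimates over $n$ gives
$$[\hat v_\perp]\lesssim\|\hat F_\perp\|+\min(1,|\xi|)\|\hat F^z\|, \tag{5.1}$$
$$[\hat v]+|\xi|\|U\hat v\|\lesssim\|\hat F\|+\Phi\|\hat v_\perp\|. \tag{5.2}$$

Here (5.2) is (2.5). Estimate (5.1) follows directly from Proposition 3, except when $n=0$ and $|\xi|<1$. In that case the swirl decouples and depends only on $F^\theta$. For the radial part, $\|\hat v^r\|\le|\xi|\|\hat w\|$ and (2.6) give $[\hat v^re_r]\lesssim|\xi|[\hat w]\lesssim|\xi|\|\hat F\|$.

By Plancherel's theorem, the mode solutions define $v\in\mathcal H$ satisfying (1.4). The field $F-Lv\in L^2$ is curl-free, so it is a gradient. Conversely, the modes of any solution in $\mathcal H$ solve (2.2) for almost every $\xi$. This proves uniqueness. We write $v=\mathcal TF$.

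### The axisymmetric case

For an axisymmetric $v\in\mathcal H$, define
$$\sigma_v^{\rm ax}(\xi)=[\hat v]+\lambda|\xi|^{1/2}\|U^{1/2}\hat v\|.$$
For $v=\mathcal TF$, Proposition 3 and (3.1) give
$$\sigma_v^{\rm ax}\lesssim\|\hat F\|. \tag{5.3}$$
We show that $\|\sigma_v^{\rm ax}\|_{L^2(\mathbb R)}$ controls the left side of (1.5). It clearly controls $\|v\|_{H^2}$, so we may assume $\Phi\ge1$. The bound for $\partial_zv$ follows from $\lambda^2\ge\Phi^{1/2}|\xi|$.

Since $\hat\varphi'=-i\xi r\hat w$,
$$2\|\hat\varphi\|^2=\int_0^1s_0(|\hat\varphi|^2)'\,dr\le|\xi|\int s_0|\hat v|^2\lesssim\Phi^{-1}\lambda^{-2}(\sigma_v^{\rm ax})^2. \tag{5.4}$$
For $|\xi|\ge1$, use $|\hat v^r|^2=|\hat\varphi|^2+s_0|\hat v^r|^2$. For $|\xi|\le1$, use the Cauchy–Schwarz bound
$$|\hat v^r(r)|^2\le\xi^2\,\frac{\log(1/s_0(r))}{2r^2}\int s_0|\hat w|^2,$$
whose middle factor is integrable. In both cases (5.4) gives
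$$\|\hat v^r\|^2\lesssim\min(1,|\xi|)\,\Phi^{-1}\lambda^{-2}(\sigma_v^{\rm ax})^2\le\Phi^{-5/3}(\sigma_v^{\rm ax})^2.$$
This proves (1.5).

### Optimality of (1.4)

Fix a divergence-free $Y_0\in C_c^\infty(\mathbb D;\mathbb R^2)$ such that $x_\perp\cdot Y_0$ is odd and not identically zero. Solve
$$-\Delta_\perp w_0=2x_\perp\cdot Y_0,\qquad \partial_rw_0+\alpha w_0=0\ \text{ on }\partial\mathbb D.$$
Then $w_0$ is odd, so it has mean zero. Pairing the equation with a fixed test function gives $\|w_0\|\gtrsim1$.

Choose a smooth planar field $Y_1$ with $\operatorname{div}Y_1=-aw_0$, and with $Y_1=0$ and $\partial_rY_1^\theta=0$ on $\partial\mathbb D$. It is obtained by solving a Neumann problem and correcting the tangential data with a stream function. For a nonzero $\chi_0\in C_c^\infty(\mathbb R)$, set
$$v=\chi_0(\delta z)(Y_0,aw_0)+\delta\,\frac{d\chi_0}{dz}(\delta z)(Y_1,0)\in\mathcal H.$$
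For fixed $\Phi$ and $\alpha$, we have $Lv=\chi_0(\delta z)(-\Delta_\perp Y_0,0)+O_{L^2}(\delta^{1/2})$. Hence, as $\delta\to0$,
$$\frac{\|w\|_{L^2(\Omega)}}{\|Lv\|_{L^2(\Omega)}}\longrightarrow\frac{a\|w_0\|}{\|\Delta_\perp Y_0\|}\gtrsim\Phi.$$
So the factor $\Phi$ is necessary even for the $L^2$ norm of $w$. ∎

## 6. Proof of Theorem 2

In each case we define a norm $\|\cdot\|_X$ on $\mathcal H$, or on its axisymmetric subspace. It is equivalent to the $H^2$ norm for fixed $\Phi$, and it uniformly controls the left side of (1.4), respectively (1.5). We prove that
$$\|\mathcal TF\|_X\le C_0\|F\|_{L^2},\qquad \|\mathcal T(v\cdot\nabla\tilde v)\|_X\le C_1(1+\Phi)^{-\gamma}\|v\|_X\|\tilde v\|_X. \tag{6.1}$$

These bounds imply the theorem. Take $\varepsilon=1/(8C_0C_1)$. Then $v\mapsto\mathcal T(F-v\cdot\nabla v)$ is a contraction of the ball
$$\|v\|_X\le2C_0\varepsilon(1+\Phi)^\gamma,$$
and its fixed point satisfies $\|v\|_X\le2C_0\|F\|_{L^2}$. By the first bound in (6.1), any solution with $\|\tilde v\cdot\nabla\tilde v\|_{L^2}\le\varepsilon(1+\Phi)^\gamma$ lies in this ball.

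For $\Phi\le1$, take $X=H^2$. Then (6.1) follows from Theorem 1 and Sobolev embedding. From now on $\Phi\ge1$.

### Common tools

Direct integration gives
$$\|\lambda^{-1}\|_{L^2(\mathbb R)}\lesssim\Phi^{-1/4},\qquad \|\lambda^{-2}\|_{L^2(\mathbb R)}\lesssim\Phi^{-1/2}. \tag{6.2}$$
For fixed $0<t\le1/2$, the Agmon and Sobolev inequalities on $\mathbb D$ give
$$\|y\|_{L^\infty}+\|\nabla_\perp y\|\lesssim\lambda^{-1}[y],\quad \|y\|_{L^{2/(1-t)}}\lesssim\lambda^{t-2}[y],\quad \|\nabla_\perp y\|_{L^{2/t}}\lesssim[y]. \tag{6.3}$$

Our norms have the form $\|v\|_X=\|\sigma_v\|_{L^2(\mathbb R)}$. The Fourier transform of a product is a convolution. Suppose the interaction of $v$ at frequency $\xi_1$ with $\tilde v$ at frequency $\xi_2$ has norm at most
$$\big(K_1(\xi_1)+K_2(\xi_2)\big)\,\sigma_v(\xi_1)\sigma_{\tilde v}(\xi_2).$$
By Young's convolution inequality and Cauchy–Schwarz, the product then has norm
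$$\lesssim(\|K_1\|_{L^2}+\|K_2\|_{L^2})\|v\|_X\|\tilde v\|_X. \tag{6.4}$$
When estimating interactions, we drop hats and normalize $\sigma_v(\xi_1)=\sigma_{\tilde v}(\xi_2)=1$. A subscript $j$ on a weight means evaluation at $\xi_j$.

### (a) General forces

Let $\nu=\min(1,|\xi|+1/\Phi)$ and $W=1+\Phi\lambda^{-2}$. The weight $\nu$ is subadditive, and $\nu\le\min(1,\lambda^3/\Phi)$. For $|\xi|\le1$ we have $\lambda^2\lesssim1+\Phi|\xi|$. It follows that
$$\nu^{-1}\lesssim W,\quad \nu W\lesssim\min(\lambda,\Phi^{1/3}),\quad |\xi|W\lesssim\lambda,\quad \nu\lambda^{-j}\le\Phi^{-j/3}\ \ (0\le j\le3). \tag{6.5}$$
Define
$$\sigma_v=[\hat v_\perp]+W^{-1}\big([\hat w]+|\xi|\|U\hat v\|\big).$$
By (5.1), (5.2) and (6.5),
$$\sigma_{\mathcal TF}\lesssim\|\hat F_\perp\|+\nu\|\hat F^z\|. \tag{6.6}$$
This proves the first bound in (6.1).

Put $t=\frac12-3\gamma\in(0,\frac12]$. The boundary condition $\partial_rw=-\alpha w$ and the trace theorem give
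$$(1+\alpha)\|w\|_{H^{1/2}(\partial\mathbb D)}+\|w\|_{H^{3/2}(\partial\mathbb D)}\lesssim\|w\|_{H^2(\mathbb D)}.$$
Interpolate to $H^{1/2+t}(\partial\mathbb D)\subset L^\infty$, and use $H^2(\mathbb D)\subset C^{0,1-t}$. We obtain the pointwise bound
$$|w|\lesssim(U/\Phi)^{1-t}\|w\|_{H^2(\mathbb D)}. \tag{6.7}$$

Set $y=(\tilde v_\perp,\nu_2\tilde w)$. By (6.3) and (6.5),
$$\|\nabla_\perp y\|\lesssim1,\qquad |\xi_2|\|y\|\lesssim|\xi_2|\lambda_2^{-2}+\nu_2\lambda_2^{-1}\lesssim\Phi^{-1/3},$$
$$|\xi_2|\|Uy\|\lesssim\min(W_2,\lambda_2)+\nu_2W_2\lesssim\Phi^{1/3}.$$
By (6.6) and $\nu(\xi_1+\xi_2)\le\nu_1+\nu_2$, it suffices to estimate four interactions.

1. We have $\|v_\perp\cdot\nabla_\perp y\|\lesssim\|v_\perp\|_{L^\infty}\lesssim\lambda_1^{-1}$.

2. Consider $|\xi_2|\|wy\|$. If $\lambda_1^2\ge\Phi$, it is $\lesssim\|w\|_{L^\infty}\lesssim\lambda_1^{-1}$. Otherwise (6.7) and Hölder's inequality give
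$$|\xi_2|\|wy\|\lesssim\Phi\lambda_1^{-2}\,\Phi^{-2(1-t)/3}\,\Phi^{-t/3}=\Phi^{(1+t)/3}\lambda_1^{-2}.$$

3. Consider $\nu_1\|v_\perp\cdot\nabla_\perp\tilde w\|$. If $\lambda_2^2\ge\Phi$, it is $\lesssim\lambda_1^{-1}$. Otherwise (6.3) and (6.5) bound it by
$$C\nu_1\lambda_1^{t-2}\,\Phi\lambda_2^{-2}\lesssim\Phi^{(1+t)/3}\lambda_2^{-2}.$$

4. We have $\nu_1|\xi_2|\|w\tilde w\|\lesssim(\nu_1W_1\lambda_1^{-2})(|\xi_2|W_2\lambda_2^{-1})\lesssim\lambda_1^{-1}$.

By (6.2) and (6.4), the bilinear constant is at most $C(\Phi^{-1/4}+\Phi^{-1/6+t/3})\lesssim\Phi^{-\gamma}$. This proves (6.1) in case (a).

### (b) Axisymmetric forces

Take $\sigma_v=\sigma_v^{\rm ax}$. The first bound in (6.1) is (5.3). We claim that, at a frequency where $\sigma_v=1$,
$$|\xi|\|U^{1/2}v\|\lesssim\Phi^{-1/4},\qquad |v|\lesssim(U/\Phi)^{1/2}\lambda^{-1},\qquad |v^r|\lesssim\Phi^{-3/4}. \tag{6.8}$$

The first bound follows from $|\xi|\le\Phi^{-1/2}\lambda^2$.

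For $r\le1/2$, the second bound follows from (6.3). At the wall, the trace inequality gives $|v(1)|\lesssim\lambda^{-3/2}$ and $|v'(1)|\lesssim\lambda^{-1/2}$. Condition (1.1) gives $\alpha|v(1)|\lesssim|v'(1)|+|v(1)|$. Hence $|v(1)|^2\lesssim(1+\alpha)^{-1}\lambda^{-2}$. For $r\ge1/2$ we now use $|v(r)-v(1)|\lesssim(1-r)^{1/2}\|v'\|$.

For the third bound, use $\varphi'=-i\xi rw$. If $r\le1/2$, then
$$|v^r|\lesssim\Phi^{-1/2}|\xi|\|U^{1/2}w\|\lesssim\Phi^{-3/4}.$$
If $r\ge1/2$, then (5.4) gives
$$|\varphi(r)|^2\lesssim|\xi|\|\varphi\|\|w\|\lesssim|\xi|\Phi^{-1/2}\lambda^{-3}\le\Phi^{-3/2}.$$
This proves (6.8).

For axisymmetric fields,
$$v\cdot\nabla\tilde v=v^r\partial_r\tilde v+w\,\partial_z\tilde v+\frac{v^\theta\tilde v^r}re_\theta-\frac{v^\theta\tilde v^\theta}re_r.$$
Let $\Pi$ solve $\partial_r\Pi=v^\theta\tilde v^\theta/r$ with $\Pi=0$ at $r=1$. The last term equals $-\nabla\Pi+(\partial_z\Pi)e_z$, and $\mathcal T$ annihilates $L^2$ gradients. Hardy's inequality $\|y\|\le\|ry'\|$, valid when $y(1)=0$, gives
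$$\|\partial_z\Pi\|_{L^2(\Omega)}\le\|\partial_z(v^\theta\tilde v^\theta)\|_{L^2(\Omega)}.$$
Also $|v^\theta|/r\le|\nabla_\perp v|$. So, up to exchanging $v$ and $\tilde v$, only two types of interaction occur. By (6.8) and (6.3), they satisfy
$$\|v^r\nabla_\perp\tilde v\|\lesssim\Phi^{-3/4}\lambda_2^{-1},\qquad |\xi_2|\,\big\||v||\tilde v|\big\|\lesssim\Phi^{-3/4}\lambda_1^{-1}.$$
By (6.2) and (6.4), the bilinear constant is $O(\Phi^{-1})$. This proves (6.1) with $\gamma=1$.

In the axisymmetric argument, $\alpha_0$ entered only through Lemma 4, and the iteration preserves the absence of swirl. So the assertions in the swirl-free setting follow as well. ∎

## References

1. Y. Wang, C. Xie, *Uniqueness and uniform structural stability of Poiseuille flows in an infinitely long pipe with Navier boundary conditions*, arXiv:2111.08200.
2. Y. Wang, C. Xie, *Uniqueness and uniform structural stability of Poiseuille flows in a periodic pipe with Navier boundary conditions*, arXiv:2111.07111.
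3. Y. Wang, C. Xie, *Uniform structural stability of Hagen–Poiseuille flows in a pipe*, arXiv:1911.00749.
4. Y. Wang, C. Xie, *Existence and asymptotic behavior of large axisymmetric solutions for steady Navier–Stokes system in a pipe*, arXiv:2001.04151.
5. K. Sha, Y. Wang, C. Xie, *Rigidity of Hagen–Poiseuille flows in a straight pipe*, arXiv:2612.01767.
6. Z. Li, Z. Wu, *Refined critical flux bounds for Leray's problem in a pipe with the Navier-slip boundary*, arXiv:2611.16668.
7. Q. Chen, D. Wei, Z. Zhang, *Linear stability of pipe Poiseuille flow at high Reynolds number regime*, arXiv:1910.14245.
8. G. P. Galdi, F. Gazzola, M. V. Korobkov, X. Ren, G. Sperone, *On the uniqueness and structural stability of Couette–Poiseuille flow in a channel for arbitrary values of the flux*, arXiv:2602.16460.
9. D. M. Burridge, P. G. Drazin, *Comments on "Stability of pipe Poiseuille flow"*, Phys. Fluids 12 (1969).
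10. H. Beirão da Veiga, *Regularity for Stokes and generalized Stokes systems under nonhomogeneous slip-type boundary conditions*, Adv. Differential Equations 9 (2004).
11. G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations: Steady-State Problems*, 2nd ed., Springer, 2011.
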